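# Finite quotients of dualizing modules and Mel'nikov's surface group conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a torsion-free hyperbolic virtually compact special group. We prove that, unless $G$ is free or a surface group, the second mod-$p$ Betti numbers of its finite-index subgroups are unbounded for every prime $p$. We deduce Mel'nikov's surface group conjecture. We also deduce that free groups are determined by their finite quotients among virtually compact special groups and among residually finite one-relator groups. The main step shows that the profinite completion of a one-ended malnormal graph of free groups is a duality group of dimension two.

## 1. Introduction

A *surface group* is the fundamental group of a closed aspherical surface. One-relator groups are assumed finitely generated. A group is *virtually special* if a finite-index subgroup is the fundamental group of a compact special cube complex. By [Ag], this includes every hyperbolic group that acts geometrically on a CAT(0) cube complex. A group is *2-free* if all its two-generator subgroups are free.

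### Previous results

In 1980 Mel'nikov asked which residually finite groups have the property that every finite-index subgroup is a one-relator group (Kourovka Notebook, Problem 7.36). The conjectured infinite examples are the free groups, the surface groups and the Baumslag–Solitar groups $BS(1,n)$.

Gardam, Kielak and Logan [GKL] proved the two-generator case. With three or more generators, Jaikin-Zapirain and Morales [JM] proved that such a group is 2-free. They also proved that it is a surface group if some finite-index subgroup $U$ has $H^2(U,\mathbb Z)\ne0$. They record that Linton can remove residual finiteness from these two statements. The case in which all these cohomology groups vanish remained open.

That case is closely related to Remeslennikov's question: is a finitely generated residually finite group with the same profinite completion as a free group itself free?

- The answer is yes among lattices in connected Lie groups [BCR].
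- Wilton [W1, W2] proved that free and surface groups are profinitely rigid among limit groups and among hyperbolic graphs of free groups with cyclic edge groups. The recent refinements [AF, JSZ] also require virtually cyclic edge groups.
- Jaikin-Zapirain [J] showed that any counterexample is residually $p$ and residually finite rationally solvable (RFRS).
- Jaikin-Zapirain and Morales [JM] proved that *surface* groups are profinitely rigid among groups with $\operatorname{cd}=2$ and $b_2^{(2)}=0$. They left the free case open.

### New results

**Theorem A.** *Let $G$ be an infinite group all of whose finite-index subgroups are one-relator groups. Suppose that $G$ is residually finite, or that it cannot be generated by two elements. Then $G$ is free, a surface group, or $BS(1,n)$ for some $n\neq0$.*

**Theorem B.** *Let $\Gamma$ be a finitely generated free group, and let $G$ be finitely generated and residually finite with $\widehat G\cong\widehat\Gamma$. Then $G\cong\Gamma$ in each of the following cases:*

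1. *$G$ is virtually special;*
2. *$G$ is a one-relator group;*
3. *$\operatorname{cd}G\le2$ and $b_2^{(2)}(G)=0$.*

*In case 1 the conclusion also holds when $\Gamma$ is a hyperbolic surface group.*

Both theorems follow from the next one. Put
$$\beta_p(G)=\sup\{\dim H^2(U,\mathbb F_p): [G:U]<\infty\}.$$

**Theorem C.** *Let $G$ be torsion-free, hyperbolic and virtually special, and let $p$ be any prime. Then $\beta_p(G)=0$ if $G$ is free, $\beta_p(G)=1$ if $G$ is a surface group, and $\beta_p(G)=\infty$ otherwise.*

A *malnormal splitting* of $G$ will mean a cocompact action without inversions on a tree $T$ such that:

- all vertex stabilizers $G_v$ and edge stabilizers $G_e$ are finitely generated free groups;
- $G_e\cap G_{e'}=1$ whenever $e\neq e'$.

The edge groups may have any finite rank.

**Theorem D.** *Let $G$ be a one-ended group with a malnormal splitting. For every prime $p$, the completion $\widehat G$ is a profinite duality group at $p$ of dimension two, and $\beta_p(G)>0$.*

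We do not construct surface subgroups, and we do not answer Remeslennikov's question for arbitrary groups.

### Method

Schmidt and Wingberg [SW] prove duality for an extension of profinite groups by computing Tate's modules
$$D_i(\mathcal G)=\varinjlim_{\mathcal U\text{ open}}H^i(\mathcal U,\mathbb F_p)^*$$
from those of the kernel and the quotient. The limit is taken along the duals of corestriction. Their key step is that the coefficient modules coming from the kernel are finite, so an open subgroup acts trivially on them and the computation moves to the quotient.

Our argument resembles this scheme, with a splitting in place of an extension. The modules coming from the vertex and edge groups are now infinite in general. The new ingredient, Lemma 2, replaces them by compatible finite modules. We then make a suitable normal subgroup act trivially, and the computation moves to a virtually free quotient.

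## 2. Quoted results

Fix a prime $p$ and write $k=\mathbb F_p$. We take "special" to mean that the cube complex admits a local isometry to a Salvetti complex. In particular, hyperplanes are embedded and two-sided.

**(Q1)** Virtually special groups are *good*: the map $H^*(\widehat G,M)\to H^*(G,M)$ is an isomorphism for every finite module $M$. See [MZ].

**(Q2)** Quasiconvex subgroups of hyperbolic virtually special groups are separable. Suppose the hyperbolic group is itself the fundamental group of a compact special cube complex. Then so is each quasiconvex subgroup, and each is a retract of a finite-index subgroup [HW].

**(Q3)** A group $G$ with a malnormal splitting is hyperbolic, with quasiconvex vertex and edge groups [BF, Ka]. Hence it is virtually special by Wise's quasiconvex hierarchy theorem [Wi]. By (Q2), every finite-index subgroup of $G_v$ contains $U\cap G_v$ for some finite-index normal subgroup $U$ of $G$.

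**(Q4)** (Tate; see [SW] or [NSW, (3.4.6)].) A profinite group $\mathcal G$ with $\operatorname{cd}_p\mathcal G=n$ is a duality group at $p$ if and only if $D_i(\mathcal G)=0$ for all $i<n$.

Other quoted results are stated where they are used.

## 3. Trees of modules

A *tree of vector spaces* over a tree $T$ consists of $k$-vector spaces $Y_v$ and $X_e$, for the vertices and edges of $T$, with an **injective** linear map $X_e\to Y_v$ whenever $v$ is an endpoint of $e$. Its *amalgam* $M$ is the quotient of $\bigoplus_vY_v$ that identifies the two images of each $X_e$.

Choosing complements and adding one vertex at a time shows that every $Y_v$ embeds in $M$. It also shows that if $e$ separates $T$ into halves $T'$ and $T''$, then
$$\Big(\sum_{v\in T'}Y_v\Big)\cap\Big(\sum_{v\in T''}Y_v\Big)=X_e\quad\text{in }M. \tag{1}$$

If a group $G$ acts on $T$ and compatibly on these spaces, we speak of a *tree of modules*. Its amalgam is a $kG$-module.

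Let $F$ be a free group with finite basis $B$, and let $S$ be its Cayley tree, with edges $\{g,gb\}$. The first lemma is a linear form of Marshall Hall's theorem. The residual finiteness it yields is known; compare [RR, GJ].

**Lemma 1.** *Let $Y$ be a finitely presented $kF$-module. Every finite subset of $Y$ lies in a finite subspace $W$ such that:*

*(a) $Y$ is the amalgam of the tree of vector spaces over $S$ with vertex spaces $gW$ and edge spaces $gW\cap gbW$;*

*(b) $W$ injects into a finite quotient module of $Y$.*

*Proof.* Take a finite presentation whose generators $y_1,\dots,y_n$ include the given subset. Choose $r$ so that the relations involve only terms $gy_i$ with $|g|\le r$. Let $W$ be the span of all $gy_i$ with $|g|\le r$. The amalgam in (a) is
$$Y'=(kF\otimes_kW)\big/\big\langle\, b\otimes w-1\otimes bw \;:\; b\in B,\ w\in W\cap b^{-1}W\,\big\rangle_{kF}.$$

Induction on $|g|$ gives $g\otimes y_i=1\otimes gy_i$ in $Y'$ for $|g|\le r$. Hence $y_i\mapsto1\otimes y_i$ respects the relations and defines a surjection $Y\to Y'$. Its composite with the natural map $Y'\to Y$ is the identity. This proves (a).

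For each $b\in B$, extend the isomorphism $b:W\cap b^{-1}W\to bW\cap W$ to a linear automorphism of $W$. This makes $W$ a $kF$-module. The action map $kF\otimes W\to W$ factors through $Y'=Y$ and is the identity on $W$. This proves (b). ∎

Thus $Y$ is *residually finite*: every nonzero element survives in a finite quotient module. The same holds for a finitely presented module over a finitely generated virtually free group. Indeed, it remains finitely presented over a free subgroup $F$ of finite index. A $kF$-submodule of finite codimension has only finitely many translates, and we may intersect them.

The next lemma is an analogue for modules of group-theoretic Dehn filling, in the sense of Osin and Groves–Manning.

**Lemma 2.** *Let $F$ act on a set $E$ with finitely many orbits, represented by $e_1,\dots,e_m$. Suppose the stabilizers $F_e$ are finitely generated and $F_e\cap F_f=1$ for $e\ne f$. Let $Y$ be a finitely presented $kF$-module. For $e\in E$, let $X_e\subseteq Y$ be a finitely generated $kF_e$-submodule, with $gX_e=X_{ge}$.*

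*Then there are finite sets $\Omega_i\subseteq X_{e_i}\setminus\{0\}$ with the following property. If subspaces $K_e\subseteq X_e$ satisfy $gK_e=K_{ge}$ and $K_{e_i}\cap\Omega_i=\emptyset$, then*
$$X_e\cap\sum_{f\in E}K_f=K_e\qquad\text{for every }e\in E.$$

*Proof.* Choose $W$ as in Lemma 1, containing generators of all the $X_{e_i}$. For a subtree $A\subseteq S$, put $Y(A)=\sum_{g\in A}gW$, where the sum is over vertices.

Let $S_{e_i}$ be the convex hull of $F_{e_i}$ in $S$, and put $S_{ge_i}=gS_{e_i}$. Then $F_e$ acts cocompactly on $S_e$, and $X_e\subseteq Y(S_e)$.

*Bounded overlaps.* The pairs $(s,e)$, with $s$ a vertex of $S_e$, form finitely many $F$-orbits, say $n$. Put $L=n^2$. Suppose $S_e\cap S_f$ has more than $L$ vertices. Then it contains $s\ne s'$ such that $(s,e)$ and $(s',e)$ lie in one orbit, and so do $(s,f)$ and $(s',f)$. The element $s's^{-1}\neq1$ then fixes both $e$ and $f$, so $e=f$. Therefore
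$$\text{for }e\ne f,\text{ the trees }S_e\text{ and }S_f\text{ share no segment of length }L. \tag{2}$$

*Choice of $\Omega_i$.* There are finitely many $F_{e_i}$-orbits of subtrees $A\subseteq S_{e_i}$ of diameter at most $2L$. Let $\Omega_i$ consist of the nonzero elements of $X_{e_i}\cap Y(A)$, as $A$ runs through orbit representatives. For $(K_e)$ as in the statement and any subtree $A\subseteq S_e$, equivariance gives
$$K_e\cap Y(A)\neq0\ \Longrightarrow\ \operatorname{diam}A>2L. \tag{3}$$

*The main argument.* It suffices to rule out an equation
$$x=y_1+\dots+y_r,\qquad r\ge1,$$
where $x\in X_e$, $0\neq y_j\in K_{f_j}$, and $e,f_1,\dots,f_r$ are distinct.

For each $j$, choose a minimal finite subtree $A_j\subseteq S_{f_j}$ with $y_j\in Y(A_j)$. Fix a vertex $o\in S_e$. Let $z$ be a vertex of $\bigcup_jA_j$ farthest from $o$, and say $z\in A_1$.

Suppose $z\in A_j$, and let $o_j$ be the vertex of $A_j$ nearest to $o$. Every geodesic from $o$ to $A_j$ passes through $o_j$. So $A_j$ lies in the ball of radius $d(o_j,z)$ about $o_j$, and (3) gives $d(o_j,z)>L$. Thus $A_j$ contains the final segment of length $L$ of $[o,z]$. If $z\in S_e$, then $S_e$ contains this segment too. By (2), the vertex $z$ therefore lies neither in $S_e$ nor in any $A_j$ with $j\ne1$.

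Let $u$ be the neighbour of $z$ towards $o$. Let $S'$ be the half of $S$ on the $u$-side of the edge $\{u,z\}$. By the choice of $z$, the tree $S'$ contains $S_e$, every $A_j$ with $j\neq1$, and the subtree $A_1'$ obtained from $A_1$ by deleting the leaf $z$. Note that $u\in A_1'$.

Write $y_1=w+y'$ with $w\in zW$ and $y'\in Y(A_1')$. Then
$$w=x-y'-\sum_{j\ne1}y_j\in Y(S').$$
By (1) and Lemma 1(a), $w\in uW$. Hence $y_1\in Y(A_1')$, contradicting the minimality of $A_1$. ∎

**Proposition 3.** *Let $G\curvearrowright T$ be a malnormal splitting, and let $M$ be the amalgam of a tree of modules over $T$. Suppose each $Y_v$ is finitely presented over $kG_v$ and each $X_e$ is finitely generated over $kG_e$. Then every nonzero element $x$ of an edge space survives in a finite quotient $kG$-module of $M$.*

*Proof.* **Step 1: finite edge modules.** For each $v$ in a set of vertex orbit representatives, apply Lemma 2 to $G_v$, the module $Y_v$, and the set of edges at $v$. This gives finitely many nonzero elements of edge spaces. Add $x$ to this list.

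Each $X_e$ embeds in some $Y_v$, so it is a residually finite $kG_e$-module by Lemma 1. We can therefore choose a $G$-equivariant family of submodules $K_e\subseteq X_e$ of finite codimension that avoid the listed elements. Put $\bar X_e=X_e/K_e$.

A finite module over a finitely generated group is finitely presented. Hence each $K_e$ is finitely generated over $kG_e$.

**Step 2: finite vertex modules.** There are finitely many $G_v$-orbits of edges at $v$. So
$$Y_v\Big/\sum_{e\ni v}K_e$$
is a finitely presented $kG_v$-module. By Lemma 2, each $\bar X_e$ with $e\ni v$ embeds in it. These finite subspaces form finitely many $G_v$-orbits, so Lemma 1 gives a finite quotient $\bar Y_v$ in which all of them still embed.

Make this choice for orbit representatives and extend equivariantly. We obtain a tree of finite modules $(\bar Y_v,\bar X_e)$.

**Step 3: passage to a virtually free quotient.** By (Q3), there is a finite-index normal subgroup $U$ of $G$ such that $U\cap G_v$ acts trivially on $\bar Y_v$ for every $v$. Let $N\trianglelefteq G$ be generated by all the groups $U\cap G_v$. Then $N\cap G_v=U\cap G_v$.

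Since $N$ is generated by elliptic elements, $N\backslash T$ is a tree [Se, I.5.4]. The group $Q=G/N$ acts on it cocompactly with finite stabilizers. So $Q$ is finitely generated and virtually free.

Stabilizers in $N$ act trivially on the corresponding finite modules. Thus $(\bar Y_v,\bar X_e)$ descends to a tree of modules for $Q$ over $N\backslash T$, with the same spaces and the same injections. Let $M'$ be its amalgam. There is a natural surjection $M\to M'$ of $kG$-modules. The element $x$ survives, because edge spaces embed in $M'$.

Finally, $M'$ is the cokernel of a map between finite sums of modules induced from finite modules over finite subgroups of $Q$. So it is finitely presented over $kQ$, and hence residually finite. ∎

## 4. The dualizing module as an amalgam

Given a malnormal splitting, say that a locally constant function $\partial G_v\to k$ *cuts* an edge $e$ at $v$ if it is nonconstant on $\partial G_e\subseteq\partial G_v$. Here the boundary of the trivial group is empty. Call the splitting *taut* if, for every $v$, every nonconstant locally constant function on $\partial G_v$ cuts at least two edges at $v$.

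The next lemma is an unfolding argument in the tradition of Whitehead and of Diao–Feighn [DF]. It parallels the removal of 1-cuts from cube complexes, due to Shepherd and used in [W3].

**Lemma 4.** *A one-ended group $G$ with a malnormal splitting has a taut malnormal splitting.*

*Proof.* Choose a malnormal splitting that minimizes
$$\kappa=\sum_v\max\{2\operatorname{rk}G_v-1,\,0\},$$
where the sum is over vertex orbits. Suppose it is not taut at $v$, and put $F=G_v$.

For a clopen set $A\subseteq\partial F$, let $c(A)$ be the number of edges $e$ at $v$ for which $\partial G_e$ meets both $A$ and its complement. The function $c$ is $F$-invariant. A level set of a function that violates tautness gives a nonempty proper clopen set $A$ with $c(A)\le1$.

Suppose $F$ is identified with the fundamental group of a finite graph $\Theta$. An edge $\epsilon$ of $\Theta$ lifts to an edge of the universal cover, which partitions $\partial F$ into two sets. Write $c(\epsilon)$ for the value of $c$ on either set. It counts the edges $e$ at $v$, with $G_e\ne1$, for which the minimal $G_e$-subtree contains this lift.

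Equivalently, immerse in $\Theta$ the core graphs of the nontrivial groups $G_e$, taking one $e$ from each $F$-orbit. Then $c(\epsilon)$ is the total number of edges of these cores that lie over $\epsilon$. In particular it is finite.

**Step 1: we can choose $\Theta$ without vertices of valence one, and with an edge $\epsilon$ such that $c(\epsilon)\le1$.**

For a basis $B$ of $F$ and a subset $I\subseteq B^{\pm1}$, let $[I]\subseteq\partial F$ be the set of infinite reduced words whose first letter is in $I$. Abbreviate $c([I])$ to $c[I]$. Note that $c[a]=c[a^{-1}]$ for each letter $a$. Choose $B$ to minimize $\sum_{b\in B}c[b]$.

For a nonempty proper subset $I\subset B^{\pm1}$, blow up the vertex of the rose to an edge $\epsilon_I$ that separates the directions in $I$ from the others. The resulting graph has no vertex of valence one. We have $c(\epsilon_I)=c[I]$, and the old edges keep their values of $c$. If $I$ contains exactly one of $a$ and $a^{-1}$, then collapsing the edge $a$ gives another rose. Minimality of $B$ therefore gives
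$$c[I]\ge c[a]\quad\text{whenever }I\text{ contains exactly one of }a,a^{-1}. \tag{4}$$

It is enough to find a nonempty proper $I$ with $c[I]\le1$.

For a finite subtree $R$ of the Cayley tree, each edge leaving $R$ determines a clopen subset of $\partial F$, which we call a *branch* of $R$. Choose $R$ minimal such that $A$ is a union of branches. If $R$ is a single vertex, then a translate of $A$ has the form $[I]$, and we are done.

Otherwise $R$ has at least two leaves. For a leaf $s$, let $H_s$ be the union of the branches at $s$. These sets are pairwise disjoint. At most one edge $e_0$ is counted by $c(A)$. If there is one, choose $s$ with $\partial G_{e_0}\not\subseteq H_s$; if not, choose any leaf $s$. Translate so that $s=1$, and let the letter $a$ be its neighbour in $R$. Then $H_s=\partial F\setminus[a]$.

By minimality of $R$, both $A$ and its complement meet $H_s$. They therefore determine a partition
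$$B^{\pm1}\setminus\{a\}=I_1\sqcup I_2$$
into nonempty sets, which we label so that $a^{-1}\in I_1$.

If $\partial G_e$ meets both $[I_1]$ and $[I_2]$, then $e=e_0$, and so $\partial G_e$ also meets $[a]$. Let $\delta\in\{0,1\}$ be the number of such $e$. Let $n_i$ be the number of $e$ for which $\partial G_e$ meets $[a]$ and $[I_i]$ but not the third set. Then
$$c[I_i]=n_i+\delta,\qquad c[a]=n_1+n_2+\delta.$$
Applying (4) to $I_1$ gives $n_2=0$. So $c[I_2]=\delta\le1$, as required.

**Step 2: simplifying the splitting.** Realize the splitting by a finite graph of spaces $Z$ whose vertex and edge spaces are finite graphs, with $\Theta$ as the vertex space for $v$. Use points, attached at vertices, for trivial edge groups. Choose every other attaching map into $\Theta$ to factor through the corresponding immersed core.

Suppose $c(\epsilon)=0$. Then nothing is attached to the interior of $\epsilon$. If $\epsilon$ does not separate $Z$, then $G$ has an infinite cyclic free factor. If it separates $Z$, then it separates $\Theta$ into two graphs of positive rank, and $G$ is a nontrivial free product. Both cases contradict one-endedness.

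Hence exactly one core $\Theta'$ has an edge $\epsilon'$ over $\epsilon$, and that edge is unique. We may use $\Theta'$ itself as the corresponding edge space, attached at this end by the immersion. Then $\epsilon$ is a free face of the square $\epsilon'\times[0,1]$. Collapse this square.

The result is a graph of spaces with the same fundamental group. The space $\Theta$ has been replaced by the components of $\Theta\setminus\operatorname{int}\epsilon$, and $\Theta'$ by those of $\Theta'\setminus\operatorname{int}\epsilon'$. The attaching maps remain $\pi_1$-injective.

The new splitting is malnormal. In the universal cover, two distinct new edge spaces either lie in distinct old edge spaces or are disjoint subtrees of the same one. In the first case their common stabilizer is trivial by assumption. In the second it fixes the bridge between them, so it is trivial because the action is free.

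Finally, $\kappa$ has decreased. If $\epsilon$ does not separate $\Theta$, the rank $r$ of $\Theta$ drops by one. Otherwise $r=r_1+r_2$ with $r_1,r_2\ge1$, and the contribution $2r-1$ becomes $2r-2$. This contradicts minimality. ∎

For a finitely generated free group $F$, let $\mathcal A(F)$ be the module of locally constant functions $\partial F\to k$ modulo constants. It is nonzero exactly when $F\neq1$.

If $F$ acts freely and cocompactly on a tree $S$, then $\mathcal A(F)\cong H^1_c(S;k)$: integrate a finitely supported 1-cochain and take its values at infinity. Hence $\mathcal A(F)$ is a finitely presented $kF$-module. For a finitely generated subgroup of $F$, an equivariant map of the corresponding trees is proper, and the induced map on $H^1_c$ is restriction of functions.

Given a malnormal splitting of $G$, let $Z$ be a finite graph of finite graphs that realizes it. This is a finite aspherical 2-complex. Put
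$$\Delta=H^2_c(\widetilde Z;k)\cong H^2(G,kG).$$

**Lemma 5.** *If the splitting is taut, then $\Delta$ is the amalgam of a tree of modules over $T$ with edge modules $X_e=\mathcal A(G_e)$ and finitely presented vertex modules.*

*Proof.* The vertex trees form a closed subspace of $\widetilde Z$. Its complement is the disjoint union of the edge trees times $(0,1)$. The long exact sequence in compactly supported cohomology gives
$$\bigoplus_{v}\mathcal A(G_v)\xrightarrow{\ \rho\ }\bigoplus_{e}X_e\longrightarrow\Delta\longrightarrow0.$$
On $\mathcal A(G_v)$ we have $\rho(f)=\sum_{e\ni v}\pm f|_{\partial G_e}$, with signs given by a $G$-invariant orientation of $T$. Define
$$Y_v=\operatorname{coker}\Big(\mathcal A(G_v)\xrightarrow{\ \rho\ }\bigoplus_{e\ni v}X_e\Big).$$
The target is a finite sum of modules induced from finitely presented modules, and the source is finitely generated. So $Y_v$ is finitely presented over $kG_v$.

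Suppose $x\in X_e$ maps to zero in $Y_v$. Then $x=\rho(f)$ for a function $f$ that cuts no edge other than $e$. By tautness $f$ is constant, so $x=0$. Thus we have a tree of modules.

Forming its amalgam identifies the two copies of each $X_e$. The result is $\operatorname{coker}\rho=\Delta$. ∎

## 5. Proof of Theorem D

Choose a taut splitting by Lemma 4. Since $G$ is one-ended, $H^0_c(\widetilde Z;k)=H^1_c(\widetilde Z;k)=0$. The finitely supported cellular cochains of $\widetilde Z$ therefore form a free $kG$-resolution
$$0\to C^0\to C^1\to C^2\to\Delta\to0.$$

For $U\le G$ of finite index, the coinvariants $C^\bullet_U$ form the cochain complex of $U\backslash\widetilde Z$. For $V\le U$ of finite index, the projection $C^\bullet_V\to C^\bullet_U$ is the transfer. Dualizing gives
$$H^i(U,k)^*\cong\operatorname{Ext}^{2-i}_{kU}(\Delta,k), \tag{5}$$
and the dual of corestriction corresponds to restriction. By (Q3) and (Q1), every such $U$ is good. Hence
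$$D_i(\widehat G)\cong\varinjlim_U\operatorname{Ext}^{2-i}_{kU}(\Delta,k). \tag{6}$$

**Degree two.** Since $G$ is not free, some $G_e$ is nontrivial, so $X_e\ne0$. By Lemma 5 and Proposition 3, $\Delta$ has a nonzero finite quotient. Some finite-index subgroup $U$ acts trivially on this quotient, so $\operatorname{Hom}_{kU}(\Delta,k)\ne0$. By (5), $H^2(U,k)\ne0$.

Thus $\beta_p(G)>0$. Goodness and $\operatorname{cd}G\le2$ now give $\operatorname{cd}_p\widehat G=2$.

**Degree one.** Consider an extension of $kU$-modules
$$0\to k\to\widetilde\Delta\to\Delta\to0.$$
The action of $U$ on $T$ is a malnormal splitting. The preimages in $\widetilde\Delta$ of the spaces $X_e$ and $Y_v$ form a tree of modules for $U$. These preimages are finitely presented over the stabilizers in $U$, being extensions of finitely presented modules.

In the amalgam all copies of $k$ are identified, and the quotient by this copy of $k$ is $\Delta$. So the amalgam is $\widetilde\Delta$.

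The submodule $k$ lies in every edge space. By Proposition 3, it injects into a finite quotient of $\widetilde\Delta$. Let $V\le U$ be a finite-index subgroup that acts trivially on this quotient. A linear functional on the quotient taking the value $1$ on $1\in k$ gives a $V$-equivariant retraction $\widetilde\Delta\to k$. So the extension splits over $V$. By (6), $D_1(\widehat G)=0$.

**Degree zero.** Since $\operatorname{cd}_p\widehat G=2$, the Sylow $p$-subgroups of $\widehat G$ are infinite. Corestriction on $H^0(-,k)$ is multiplication by the index, so $D_0(\widehat G)=0$.

Theorem D now follows from (Q4). ∎

## 6. Proof of Theorem C

**Lemma 6.** *Let $G$ be a non-free hyperbolic group that is the fundamental group of a compact special cube complex $C$. Then $G$ has a one-ended quasiconvex subgroup with a malnormal splitting.*

*Proof.* This is the standard hierarchy argument. Hyperplane stabilizers are quasiconvex, and so separable. A separable quasiconvex subgroup of a torsion-free hyperbolic group is malnormal in some finite-index subgroup that contains it [HrW]. Apply this to representatives of the finitely many hyperplane orbits, and pass to a finite-index normal subgroup contained in all the resulting subgroups.

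We may thus assume that no nontrivial element of $G$ stabilizes two distinct hyperplanes of $\widetilde C$ in the same $G$-orbit. The group is still non-free, by Stallings' theorem that torsion-free virtually free groups are free.

Among the connected locally convex subcomplexes of $C$ with non-free fundamental group, choose one, $C_0$, with the fewest edges. Then $\widetilde C_0$ is convex in $\widetilde C$, and $P=\pi_1C_0$ is quasiconvex in $G$.

Let $h$ be a hyperplane of $C$ that meets $C_0$. The group $P$ acts cocompactly on the tree dual to the lifts of $h$ that meet $\widetilde C_0$. The vertex groups are fundamental groups of components of the union of the cubes of $C_0$ disjoint from $h$. These components are locally convex and have fewer edges, so the vertex groups are free.

All stabilizers are finitely generated, by compactness. By convexity, distinct edges of the tree correspond to distinct lifts of $h$. So this is a malnormal splitting of $P$.

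By the theorems of Grushko and Stallings, $P$ has a one-ended free factor $H$, and $H$ is quasiconvex. By Kurosh's theorem, $H$ meets each vertex or edge stabilizer in a free factor of that stabilizer, so these intersections are finitely generated. The action of $H$ on its minimal subtree is therefore a malnormal splitting. ∎

*Proof of Theorem C.* The values for free groups and surface groups are clear, so suppose $G$ is neither. Then no finite-index subgroup is free or a surface group, by Stallings' theorem and Nielsen realization [Ke]. We may therefore assume that $G$ is the fundamental group of a compact special cube complex.

Wilton proved that a hyperbolic fundamental group of a compact non-positively curved cube complex has a one-ended quasiconvex subgroup of infinite index, unless it is free or a surface group [W3, Theorem A]. By (Q2), Lemma 6 applies to this subgroup. Theorem D then gives a quasiconvex subgroup $H\le G$ of infinite index with $H^2(H,k)\ne0$.

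By a theorem of Arzhantseva [Ar], an infinite-index quasiconvex subgroup $H$ of a torsion-free non-elementary hyperbolic group lies in a quasiconvex subgroup $H*\mathbb Z$. Let $H_n$ be the kernel of the map $H*\mathbb Z\to\mathbb Z/n$ that kills $H$. It is the free product of $\mathbb Z$ and $n$ copies of $H$, so $\dim H^2(H_n,k)\ge n$.

By (Q2), $H_n$ is a retract of a finite-index subgroup $U_n\le G$. Hence $\dim H^2(U_n,k)\ge n$. ∎

## 7. Proof of Theorem A

We use two results on one-relator groups.

**(Q5)** A torsion-free one-relator group that is not 2-free has a two-generator subgroup $P$ into which every non-free two-generator subgroup is conjugate [LW, Theorem 1.5 and Corollary 1.10]. Necessarily $P$ is non-free.

**(Q6)** A 2-free one-relator group is hyperbolic and virtually special [LW, Li1].

Assume that $G$ is not free. Gardam, Kielak and Logan [GKL] show that $G$ is torsion-free. They also show that $G\cong BS(1,n)$ if $G$ is residually finite and two-generated. So assume that $G$ needs at least three generators.

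Since $G$ maps onto $\mathbb Z$, it has a subgroup $G_1$ of index two. This subgroup has a presentation with at least five generators and two relators, so $b_1(G_1)\ge3$.

We claim that $G_1$ is 2-free. As noted in the introduction, this is due to [JM] in the residually finite case and to Linton in general. We include a proof for completeness.

Suppose not, and take $P\le G_1$ as in (Q5). Since $b_1(G_1)\ge3$, there is an epimorphism $\phi:G_1\to\mathbb Z$ that kills $P$. Choose $t$ with $\phi(t)=1$, and put $U=\phi^{-1}(2\mathbb Z)$.

The group $U$ is a torsion-free one-relator group containing $P$ and $tPt^{-1}$. Let $P'\le U$ be given by (Q5). There are $u_0,u_1\in U$ and $g\in G_1$ with
$$u_0Pu_0^{-1}\le P',\qquad (u_1t)P(u_1t)^{-1}\le P',\qquad gP'g^{-1}\le P.$$
One of $gu_0$ and $gu_1t$ has odd image under $\phi$. Call it $z$. Then $zPz^{-1}\le P$ and $\phi(z)\neq0$.

Take the Magnus–Moldavanskii HNN splitting of $G_1$ associated with $\phi$ [LS, IV.5]. Its tree has free edge stabilizers and a height function $\eta$ with $\eta(\gamma x)=\eta(x)+\phi(\gamma)$. Since $P\le\ker\phi$ is finitely generated, it preserves a subtree $R$ on which $\eta$ is bounded.

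For large $n$, the subtrees $R$ and $z^nR$ are disjoint. The group $z^nPz^{-n}\le P$ preserves both, so it fixes an edge of the bridge between them. Hence it is free. This is a contradiction, and the claim follows.

By (Q6), $G_1$ is hyperbolic and virtually special, and hence so is $G$. Every one-relator group $U$ satisfies $\dim H^2(U,\mathbb F_2)\le1$, so $\beta_2(G)\le1$. By Theorem C, $G$ is a surface group. ∎

## 8. Proof of Theorem B

The group $\widehat\Gamma$ has finite cohomological dimension, so it is torsion-free. Hence $G$ is torsion-free.

**Case 1.** Let $\Gamma$ be free or a hyperbolic surface group, and take $k=\mathbb F_2$. By (Q1), corresponding finite-index subgroups of $G$ and $\Gamma$ have isomorphic cohomology rings over $k$.

Suppose $G$ is not hyperbolic. A non-hyperbolic virtually special group contains $\mathbb Z^2$ [CH], and this subgroup is a retract of some finite-index subgroup $U$ [Mi]. So the restriction $H^2(U,k)\to H^2(\mathbb Z^2,k)$ is onto. This is impossible if $\Gamma$ is free.

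If $\Gamma$ is a hyperbolic surface group, this restriction is an isomorphism. Also $\dim H^1(U,k)\ge3$, and the cup product on $H^1(U,k)$ is nondegenerate. Some nonzero class in $H^1(U,k)$ restricts to zero on $\mathbb Z^2$. That class lies in the radical of the cup product, a contradiction.

Thus $G$ is hyperbolic, and $\beta_2(G)=\beta_2(\Gamma)$. By Theorem C, $G$ is free if $\Gamma$ is free, and a surface group if $\Gamma$ is one. Within each of these classes a group is determined by its abelianization, which is a profinite invariant. So $G\cong\Gamma$.

**Cases 2 and 3.** Now $\Gamma$ is free. By [J], $G$ is RFRS and residually $p$ for every prime $p$. In particular $G$ is parafree: it is residually nilpotent and has the same lower central quotients as $\Gamma$. Baumslag proved that parafree groups are 2-free [Ba].

In case 2, $G$ is therefore virtually special by (Q6), and case 1 applies.

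In case 3 we may assume $\operatorname{cd}G=2$, since groups of smaller cohomological dimension are free. We use three results, in which the free kernel is allowed to have infinite rank.

- A finitely generated RFRS group with $\operatorname{cd}=2$ and $b_2^{(2)}=0$ is virtually free-by-cyclic [Fi].
- A finitely generated free-by-cyclic group without Baumslag–Solitar subgroups is hyperbolic [Mu, Corollary 5.3.6].
- A hyperbolic free-by-cyclic group is cocompactly cubulated, by [Li2] together with work of Hagen and Wise. Hence it is virtually special [Ag].

A 2-free group has no Baumslag–Solitar subgroup. So $G$ is virtually special, and case 1 applies again. ∎
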